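\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\eps}{\epsilon}
\newcommand{\lr}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title[Asymptotic stability near Klein-Gordon solitons]{Asymptotic stability near Klein-Gordon solitons in 1D: all powers $p>3$ without parity, and the quartic case in the energy space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing Klein-Gordon equation on the line, on the center-stable manifold of its solitons. For every real power $p>3$ and localized perturbations with no symmetry, we prove decay at the linear rate and scattering. With two weights, the radiation decays locally like $t^{-3/2}$ and the soliton approaches its final trajectory like $t^{-1}$. Both rates are attained. For the nonlinearity $u^4$, we show that even solutions scatter in the energy space, with no localization assumption. These results extend the theorem of Kairzhan and Pusateri, which concerns the quartic equation with even and localized data.
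\end{abstract}

\maketitle

\section{Introduction}

\subsection{The problem}
Let $p>3$ be real, and consider real solutions of
\begin{equation}\label{nlkg}
\partial_t^2u-\partial_x^2u+u=f(u),\qquad f(u)=|u|^{p-1}u\quad\text{or}\quad f(u)=|u|^p .
\end{equation}
This includes $f(u)=u^4$. We write $\vec u=(u,u_t)$ and $\HH=H^1\times L^2$. The static soliton and the data of its boosts are
\[
Q(x)=\Big(\tfrac{p+1}2\sech^2\tfrac{(p-1)x}2\Big)^{\frac1{p-1}},\qquad
\vec Q_\beta=\big(Q(\gamma x),-\beta\gamma Q'(\gamma x)\big),\qquad \gamma=(1-\beta^2)^{-1/2}.
\]
The linearized operator is $L=-\partial_x^2+1+V$ with $V=-f'(Q)$. After rescaling, $V$ becomes $-s(s+1)\sech^2x$ with $s=\frac{p+1}{p-1}\in(1,2)$, so the following facts are classical (see \cite{CGNT}).
\begin{itemize}
\item[-] The continuous spectrum is $[1,\infty)$. We denote its projection by $P_c$.
\item[-] There are exactly two eigenvalues: $L\rho=-\Omega^2\rho$ with $\rho=cQ^{(p+1)/2}$, $\Omega>0$, and $LQ'=0$.
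\item[-] The potential is generic: $L\varphi=\varphi$ has no nonzero bounded solution.
\end{itemize}

\subsection{Center-stable manifold and earlier work}
We say that a solution $\vec u\in C([0,\infty);\HH)$ is \emph{$\delta$-trapped with velocity $\beta_0$} if
\[
\sup_{t\ge0}\ \inf_{y\in\R}\ \|\vec u(t)-\vec Q_{\beta_0}(\cdot-y)\|_{\HH}\le\delta .
\]
By Nakanishi-Schlag \cite[Theorem 1.1]{NS}, the solutions that stay near the soliton family form, locally, a $C^1$ manifold of codimension one in $\HH$, transverse at $\vec Q_0$ to $(\rho,\Omega\rho)$. By conservation of momentum, its points near $\vec Q_{\beta_0}$ are trapped in the above sense. For even solutions see also \cite{BJ,KMM}.

Three results describe the asymptotics of \emph{even} trapped solutions. Krieger-Nakanishi-Schlag \cite{KNS} proved scattering in $\HH$ for $p>5$. Kowalczyk-Martel-Mu\~noz \cite{KMM} proved convergence on bounded intervals for $p>3$. Kairzhan-Pusateri \cite{KP} treated $f(u)=u^4$ with perturbations of size $\eps$ in the space $\Sigma_1$ defined below. Writing $u=Q+a(t)\rho+\chi$, they proved scattering and
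\begin{equation}\label{KP}
|a(t)|\lesssim\eps\lr t^{-2},\qquad \|\chi\|_{L^\infty}\lesssim\eps\lr t^{-1/2},\qquad \|\lr x^{-2}\chi\|_{L^\infty}\lesssim\eps\lr t^{-1}.
\end{equation}
They expected three extensions: to all real $p>3$, to data without parity, and, for more localized data, to the local rate $t^{-3/2}$ predicted by Bizo\'n-Chmaj-Szpak \cite{BCS}.

For other models, asymptotics on the whole line without symmetry are known for kinks with very flat nonlinearities \cite{KK}, for the sine-Gordon kink \cite{CL}, and for some Schr\"odinger solitons \cite{CG}. The energy space results for moving kinks in \cite{KMMV,CLY} are local in space. The recent paper \cite{CDKP} treats a quartic equation with a fixed potential and an internal mode, for weighted data.

\subsection{Main results}
For $n=1,2$ let
\[
\|\vec v\|_{\Sigma_n}:=\|\vec v\|_{H^3\times H^2}+\|\lr x^n\vec v\|_{H^n\times H^{n-1}}.
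\]

\begin{theorem}\label{thm1}
Let $p>3$, $|\beta_0|<1$ and $n\in\{1,2\}$. There is $\delta>0$ with the following property. Let $u$ be $\delta$-trapped with velocity $\beta_0$, and let $\eps:=\|\vec u(0)-\vec Q_{\beta_0}\|_{\Sigma_n}\le\delta$. Then there is an inertial frame $(t',x')$, with velocity $\beta_0+O(\eps)$ and origin within $O(\eps)$ of $(0,0)$, in which
\[
u=Q(x'-\theta(t'))+v(t',x'),\qquad \lr{v,Q'(\cdot-\theta)}=0,
\]
and, for all $t'\ge0$,
\begin{equation}\label{main}
\begin{aligned}
\|v\|_{L^\infty}&\lesssim\eps\lr{t'}^{-1/2},&
\|\lr{x'}^{-n-1}v\|_{L^\infty}&\lesssim\eps\lr{t'}^{-(n+1)/2},\\
|\lr{v,\rho(\cdot-\theta)}|&\lesssim\eps\lr{t'}^{-n-1},&\qquad
|\theta|+\lr{t'}|\dot\theta|&\lesssim\eps^2\lr{t'}^{-n/2}.
\end{aligned}
\end{equation}
In the original variables, the traveling soliton $Q_\infty(t,x):=Q(x')$ satisfies
\begin{equation}\label{scat}
\|u(t)-Q_\infty(t)\|_{L^\infty}\lesssim\eps\lr t^{-1/2},\qquad
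\lim_{t\to\infty}\|\vec u(t)-\vec Q_\infty(t)-\vec v_\infty(t)\|_\HH=0
\end{equation}
for some free Klein-Gordon wave $v_\infty$. If $\beta_0=0$ and $u$ is even, then $(t',x')=(t,x)$ and $\theta\equiv0$.
\end{theorem}

\begin{theorem}\label{thm2}
Take $n=2$ in Theorem \ref{thm1} and drop the primes. There is a complex solution $\Phi$ of $L\Phi=\Phi$ such that, locally uniformly in $x$,
\[
v(t,x)=t^{-3/2}\operatorname{Re}\big(e^{-it}\Phi(x)\big)+o(t^{-3/2}),\qquad
\lim_{t\to\infty}t\,\theta(t)=\frac{|\Phi'(-\infty)|^2-|\Phi'(+\infty)|^2}{8\|Q'\|_{L^2}^2}.
\]
There are solutions with arbitrarily small $\eps$ for which $\Phi$ and this limit are both nonzero.
\end{theorem}

\begin{theorem}\label{thm3}
Let $f(u)=u^4$. If $\delta$ is small, every even solution that is $\delta$-trapped with velocity $0$ scatters to $Q$: for some free Klein-Gordon wave $v_\infty$,
\[
\lim_{t\to\infty}\|\vec u(t)-(Q,0)-\vec v_\infty(t)\|_{H^1(\R)\times L^2(\R)}=0 .
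\]
\end{theorem}

\begin{remark}[Comparison with \cite{KP}]
The bounds \eqref{KP} are the even, quartic, $n=1$ case of \eqref{main}. Theorems \ref{thm1} and \ref{thm2} give all three expected extensions. They also show that, without parity, the law of \cite{BCS} holds only after modulation: the local distance to the final soliton can be of exact order $1/t$.
\end{remark}

\begin{remark}[The energy space]
The power $4$ is mass-subcritical, and in \cite{KP} scattering in $\HH$ was not expected in this range. Theorem \ref{thm3} uses the fact that five Klein-Gordon waves cannot resonate if four of them have nearly the same velocity. Related results are known for the quartic KdV equation \cite{Tao,KM}, and for small solutions of quadratic Klein-Gordon equations in dimensions $d\ge2$ \cite{Sch}.
\end{remark}

\begin{remark}[Range of validity]
The local rates in \eqref{main} fail for the linearized flow when $p\le3$, since $L$ then has a threshold resonance or an internal mode. See \cite{LS} for $p=3$. We do not settle the case of data that are neither even nor localized.
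\end{remark}

\subsection{Strategy of the proof}\label{strategy}
Let $u$ be $\delta$-trapped with velocity $0$. The implicit function theorem gives a unique $\theta\in C^2$ such that, with $q=Q(\cdot-\theta)$,
\[
u=q+v,\qquad\lr{v,q'}=0,\qquad\|\vec v\|_\HH+|\dot\theta|\lesssim\delta .
\]
Setting $\mathcal N(q,v)=f(q+v)-f(q)-f'(q)v-f(v)$, we have
\begin{equation}\label{veq}
v_{tt}+Lv=G+f(v),\qquad G=\ddot\theta q'-\dot\theta^2q''+(f'(q)-f'(Q))v+\mathcal N(q,v).
\end{equation}
For a small fixed $\eta\le1/8$, chosen in Lemma \ref{modes}, we measure local decay by
\[
m(t)=\|\omega v\|_{H^1}+\|\omega v_t\|_{L^2},\qquad\omega=\sech(\eta(x-\theta)),\qquad M=m+|\dot\theta|.
\]

Section \ref{lin} constructs an operator $U$ with $UL=(1-\partial_x^2)U$. The functions $w_\pm=U[v(t,\pm\,\cdot)]$ solve flat equations, and $v(\pm x)=w_\pm(x)$ for $x\ge0$ up to localized errors. We can therefore use Klainerman's fields \cite{Kl}
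\[
\Gamma\in\{\partial_t,\partial_x,Z\},\qquad Z=t\partial_x+x\partial_t,
\]
and estimate $f(v)$ by the chain rule. This is what allows non-integer powers. For other ways to combine vector fields with potentials see \cite{CGV,DK}. The localized terms are treated by a smoothing estimate, as in \cite{KP}.

Let $D=-i\partial_x$, $\Lambda=D\lr D^{-1}$ and $S(t)g=\mathcal F^{-1}(e^{-it\lr k}g)$. For a real function $w(t,x)$ define
\[
g_w=e^{it\lr k}(\widehat{w_t}-i\lr k\widehat w),\qquad [w]=\|g_w\|_{H^1_k},\qquad
\ell_A[w]=\|\lr x^{-A}\Lambda S(t)g_w\|_{L^2}.
\]
With $\nu=(p-3)/8$ and all time norms taken over $[0,T]$, let
\begin{align*}
\|w\|_{(1)}&=\sup_t\,[w]+\|\lr t^{3/4}\ell_2[w]\|_{L^2_t},\\
\|w\|_{(2)}&=\|w\|_{(1)}+\sup_t\Big(\lr t^{3/2}\ell_2[w]+\lr t^{-\nu}\sum_\Gamma[\Gamma w]\Big),\\
X&=\sup_t\Big(\|\vec v\|_{H^3\times H^2}+\lr t^{\frac12}\|v\|_{L^\infty}+\lr t^{\frac{n+1}2}m\Big)+\|\lr t^{3/4}m\|_{L^2_t}+\sum_\pm\|w_\pm\|_{(n)}.
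\end{align*}

\begin{proposition}\label{apriori}
Let $u$ be $\delta$-trapped with velocity $0$, with $\vec u(0)\in\Sigma_n$ and $\theta(T)=\dot\theta(T)=0$. If $\delta$ and $X$ are small, then on $[0,T]$, with constants independent of $T$,
\begin{gather*}
X+\lr t^{\frac{n+1}2}\|\lr x^{-n-1}v\|_{L^\infty}+\lr t^{n+1}|\lr{v,\rho(\cdot-\theta)}|\lesssim\|\vec v(0)\|_{\Sigma_n}+X^2,\\
|\theta|+\lr t|\dot\theta|\lesssim X^2\lr t^{-n/2}.
\end{gather*}
\end{proposition}

We impose the condition at time $T$ by changing the inertial frame. This is a relativistic form of the idea of freezing the parameters at the final time \cite{BP}, and it lets us work with the scalar operator $L$ throughout.

\subsection{Proof of Theorem \ref{thm1}}
We use Proposition \ref{apriori} and Lemma \ref{frames} on changes of frame. By that lemma we may assume $\beta_0=0$ when proving \eqref{main}.

Given $\tau\ge0$, consider the frame with origin $(\tau,y)$ and velocity $\beta$. Evaluate $(\lr{u,Q'},\lr{u_{t'},Q'})$ at time $0$ of this frame. For the solution $Q(x-\theta(\tau))$, this function of $(y,\beta)$ vanishes at $(\theta(\tau),0)$ and has Jacobian matrix $\|Q'\|_{L^2}^2I$ there. For $u$ it differs by $O(\delta)$ in $C^1$, by Lemma \ref{frames} and after using the equation to eliminate $u_{t't'}$. So it has a unique nearby zero $(y_\tau,\beta_\tau)$, which is continuous in $\tau$ and has $\beta_\tau=O(\delta)$.

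Slide the origin of this frame along its time axis to $(0,x_\tau)$, where $x_\tau=y_\tau-\beta_\tau\tau$. Perform the decomposition of Section \ref{strategy} in the resulting frame. Then $\theta(T)=\dot\theta(T)=0$ at $T=\tau(1-\beta_\tau^2)^{1/2}$. Put
\[
B(\tau)=|x_\tau|+|\beta_\tau|+X .
\]
By Lemma \ref{frames}, $B(0)\lesssim\eps$. Moreover, while $B$ is small, it is continuous and $u$ is $C\delta$-trapped in the new frame. There the initial data are within $O(\eps)$ in $\Sigma_n$ of those of $Q(x_\tau+\gamma_\tau(x'+\beta_\tau t'))$. Hence
\[
|\theta(0)+x_\tau|+|\dot\theta(0)+\beta_\tau|+\|\vec v(0)\|_{\Sigma_n}\lesssim\eps+B^2 .
\]
Proposition \ref{apriori} now gives $B\lesssim\eps+B^2$, so $B(\tau)\lesssim\eps$ for all $\tau$.

Choose $\tau_j\to\infty$ along which $(x_\tau,\beta_\tau)$ converges. By the continuity in Lemma \ref{frames}, the estimates pass to the limiting frame on each bounded time interval. This proves \eqref{main}, and also $X\lesssim\eps$ with $T=\infty$. For even $u$, uniqueness gives $y_\tau=\beta_\tau=0$ and $\theta\equiv0$.

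Now return to the original variables and general $\beta_0$, with $\bar\beta$ as in Lemma \ref{frames}. Where $t\ge2+\bar\beta|x|$ we have $t'\approx t$, and the first part of \eqref{scat} follows from \eqref{main}. Elsewhere it follows from the pointwise bound in Lemma \ref{frames} and the exponential decay of $Q$.

Extend $\theta$ to a $C^2$ function vanishing for $t'\le-1$, and regard $v=u-Q(x'-\theta(t'))$ as a function of $(t,x)$. Then
\[
(\Box+1)v=f(v)+\widetilde G,\qquad|\widetilde G|\lesssim e^{-|x'|}(|v|+|\ddot\theta|+\dot\theta^2).
\]
We have $dx\,dt=dx'dt'$ and $\lr t\lesssim\lr{t'}\lr{x'}$. Also $\lr{t'}\lesssim\lr{x'}$ where $t'<0\le t$. So $X\lesssim\eps$ and \eqref{mod} give $\iint_{t\ge0}\lr t^{3/2}\widetilde G^2<\infty$, and thus $\widetilde G\in L^1_tL^2_x$. Since $\|f(v)\|_{L^2}\lesssim\lr t^{-(p-1)/2}\|v\|_{L^2}$, the energy inequality and Gronwall's lemma show that $(\Box+1)v\in L^1_tL^2_x$. Hence $v$ scatters. As $\theta,\dot\theta\to0$, this proves \eqref{scat}. \qed

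\subsection{Notations}
We write $\|\cdot\|$ for the $L^2(\R)$ norm, $\lr x=(1+x^2)^{1/2}$, $\Box=\partial_t^2-\partial_x^2$, $\widehat h(k)=\int e^{-ikx}h\,dx$ and $h_\pm(x)=h(\pm x)$. We often use that $f\in C^3$ with $|f^{(j)}(u)|\lesssim|u|^{p-j}$ for $j\le3$. We also use that a Fourier multiplier which is bounded together with all its derivatives acts boundedly on polynomially weighted Sobolev spaces.

\section{Linear theory}\label{lin}

\subsection{Jost functions and the distorted Fourier transform}
We recall some standard scattering theory; see \cite{DT} and \cite[Section 2]{KP}. Let $J(x,k)=e^{ikx}(1+a(x,k))$ solve $LJ=\lr k^2J$, with $a\to0$ as $x\to+\infty$. Then
\[
a(x,k)=\int_0^\infty\frac{e^{2iky}-1}{2ik}\,V(x+y)\big(1+a(x+y,k)\big)\,dy .
\]
All derivatives of $V$ are $O(e^{-2|x|})$. Iterating and differentiating this equation gives, for $j,l\ge0$,
\begin{equation}\label{jost}
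|\partial_x^j\partial_k^la(x,k)|\lesssim\lr k^{-1}\min\big(e^{-x},\lr x^{l+1}\big).
\end{equation}
Since $V$ is even, the transmission and reflection coefficients satisfy
\[
\psi(x,k):=\mathsf T(k)J(-x,k)=J(x,-k)+\mathsf R(k)J(x,k).
\]
They are smooth and bounded with all derivatives, and $\operatorname{Re}(\mathsf T\overline{\mathsf R})=0$. Genericity gives $\mathsf T(0)=0\ne\mathsf T'(0)$. Define
\[
\widehat{Uh}(k)=\int\psi(y,k)h(y)\,dy,\qquad k\in\R .
\]
Then $U$ preserves real functions and $UL=(1-\partial_x^2)U$. The eigenfunction expansion reads
\begin{equation}\label{inv}
P_ch(x)=\frac1{4\pi}\sum_\pm\int\psi(\pm x,-k)\,\widehat{Uh_\pm}(k)\,dk=\frac1{2\pi}\int J(x,k)\,\widehat{Uh}(k)\,dk .
\end{equation}
The two forms agree because the relations above give $\sum_\pm\psi(\pm x,-k)\psi(\pm y,k)=\sum_\pm J(x,\pm k)\psi(y,\pm k)$.

Fix a smooth $\sigma$ with $\sigma=0$ on $(-\infty,-1]$ and $\sigma(x)+\sigma(-x)=1$. Let
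\[
U_0h=\sigma h+\mathsf R(D)(\sigma h)_-+\mathsf T(D)\big((1-\sigma)h\big),\qquad\omega_0=\sech(\eta x).
\]

\begin{lemma}\label{Ulem}
\emph{(i)} $U=U_0+K$, where $\|\lr x^2Kh\|_{H^j}\lesssim\|\sech(x/2)h\|_{H^j}$ for $j\ge0$.

\emph{(ii)} For $x\ge0$ we have $P_ch=Uh+K_1Uh$, where
\[
|K_1w(x)|\lesssim e^{-x}\|w\|_{L^\infty},\qquad|\partial_x^jK_1w(x)|\lesssim e^{-x}\|w\|_{H^j}.
\]

\emph{(iii)} For $A=1,2$,
\begin{align*}
\|\lr x^{-A-1}P_ch\|_{L^\infty}+\|\omega_0P_ch\|_{H^1}&\lesssim\sum_\pm\|\lr x^{-A}DUh_\pm\|,\\
\|\omega_0P_ch\|&\lesssim\sum_\pm\|\lr x^{-A}\Lambda Uh_\pm\|.
\end{align*}
\end{lemma}

\begin{proof}
(i) Use the second expression for $\psi$ on $\sigma h$ and the first on $(1-\sigma)h$. The pure exponentials give $U_0$. The kernel of $h\mapsto\widehat{Kh}$ is
\[
\sigma(y)\big(e^{-iky}a(y,-k)+\mathsf R(k)e^{iky}a(y,k)\big)+(1-\sigma(y))\mathsf T(k)e^{-iky}a(-y,k).
\]
By \eqref{jost}, the coefficients of $e^{\pm iky}$ are $O(\lr k^{-1}e^{-|y|})$ with all derivatives. Differentiate up to twice in $k$ and integrate by parts $j$ times in $y$.

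(ii) By \eqref{inv}, $K_1w(x)=\frac1{2\pi}\int e^{ikx}a(x,k)\widehat w(k)\,dk$. We have $\|\partial_x^ja(x,\cdot)\|_{H^1_k}\lesssim e^{-x}$, and functions in $H^1_k$ have integrable Fourier transforms. Both bounds follow.

(iii) Write $\mathsf T(-k)=\mathsf t(k)k/\lr k$, where $\mathsf t$ is bounded with all derivatives. With $\varphi=\mathsf t(D)\Lambda Uh$, the $+$ term in the first form of \eqref{inv} is
\[
\frac12\varphi(x)+\frac1{4\pi}\int e^{ikx}a(-x,-k)\widehat\varphi(k)\,dk .
\]
By \eqref{jost}, $\|e^{ikx}a(-x,-k)\|_{H^A_k}\lesssim\lr x^{A+1}$. So the integral is $O(\lr x^{A+1}\|\lr\cdot^{-A}\varphi\|)$, and likewise its derivative is $O(\lr x^{A+1}\|\lr\cdot^{-A}\varphi\|_{H^1})$. Finally $\|\lr\cdot^{-A}\varphi\|_{H^1}\lesssim\|\lr\cdot^{-A}DUh\|$. The $-$ term is symmetric.
\end{proof}

\subsection{Linear estimates and local decay}
Differentiating $e^{-it\lr k}g$ in $k$ gives
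\begin{equation}\label{id}
t\Lambda S(t)g=xS(t)g-iS(t)g'.
\end{equation}
The next estimates are of a standard type. The gain from the factor $\Lambda$ is used, for instance, in \cite{LLS}.

\begin{lemma}\label{flat}
For $A=1,2$,
\begin{gather}
\|\lr D^{-1}S(t)g\|_{L^\infty}\lesssim\lr t^{-\frac12}\big(\|g\|_{H^1}+\|\lr k^2g\|\big),\qquad
\|\lr D^{-1}S(t)g\|_{L^4}\lesssim\lr t^{-\frac14}\|g\|_{H^1},\label{disp}\\
\|\lr x^{-1}S(t)g\|\lesssim\lr t^{-\frac12}\|g\|_{H^1},\qquad
\|\lr x^{-A}\Lambda S(t)g\|\lesssim\lr t^{-\frac{A+1}2}\|g\|_{H^A},\label{loc}\\
\|\lr t^{-1/4}S(t)g\|_{L^\infty_xL^2_t}+\|\Lambda S(t)g\|_{L^\infty_xL^2_t}\lesssim\|g\|.\label{smooth}
\end{gather}
\end{lemma}

\begin{proof}
Let $g_N$ be the smooth dyadic piece of $g$ on $\lr k\approx N\ge1$. Stationary phase gives
\begin{equation}\label{dyadic}
\|S(t)g_N\|_{L^\infty}\lesssim\lr t^{-1/2}N^{3/2}\|\mathcal F^{-1}g_N\|_{L^1}\lesssim\lr t^{-1/2}N^{3/2}\|g_N\|^{1/2}\|g\|_{H^1}^{1/2}.
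\end{equation}
Summation proves the first part of \eqref{disp}. Interpolation with the $L^2$ bound gives the second, with the summable factor $N^{-1/4}$.

In \eqref{loc}, the case $A=1$ follows from \eqref{id}. It implies the first estimate for $|k|\gtrsim1$, and \eqref{dyadic} covers $|k|\lesssim1$. The case $A=2$ then follows from \eqref{id}.

For \eqref{smooth}, change variables to $s=\lr k-1$ on each half-line $\pm k>0$. Plancherel's theorem handles the second term, and the first term for $|k|\ge1$. For $|k|\le1$, the function $H(s)=e^{ikx}g\,\frac{dk}{ds}$ has $\|s^{1/4}H\|\lesssim\|g\|$. Now apply Hardy's inequality $\||t|^{-1/4}\widehat H\|\lesssim\||s|^{1/4}H\|$.
\end{proof}

For real $w$ we have $S(t)g_w=w_t-i\lr Dw$. The real and imaginary parts of $\Lambda S(t)g_w$ are $-w_x$ and $-i\Lambda w_t$. In particular \eqref{id} gives $Zw=\operatorname{Re}(iS(t)\partial_kg_w)$. Therefore
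\begin{equation}\label{wb}
\|w\|+\|\Gamma w\|+\lr t^{-1}\|xw\|+\lr t^{1/4}\|w\|_{L^4}+\lr t\,\ell_1[w]\lesssim[w].
\end{equation}

We use the following norms on $[0,T]$ for localized and non-localized sources:
\begin{gather*}
\|F\|_{W_1}=\|\lr t^{5/4}\lr x^2F\|_{L^2_tH^1},\qquad\|F\|_{W_2}=\|\lr t^{5/2}\lr x^2F\|_{L^\infty_tH^1},\\
\|F\|_{Y_n}=\sum_{|\alpha|\le n}\|\Gamma^\alpha F\|_{L^1_tL^2}+\sum_{|\alpha|<n}\|\lr x\Gamma^\alpha F\|_{L^\infty_tL^2}+\|\lr tF\|_{L^\infty_tL^2}+\|\lr x^nF(0)\|.
\end{gather*}

\begin{lemma}\label{inhom}
If $(\Box+1)w=F_1+F_2$, then $\|w\|_{(n)}\lesssim\|\vec w(0)\|_{\Sigma_n}+\|F_1\|_{W_n}+\|F_2\|_{Y_n}$.
\end{lemma}

\begin{proof}
If $(\Box+1)w=F$, then $(\Box+1)\Gamma w=\Gamma F$ and $\partial_tg_w=e^{it\lr k}\widehat F$. A direct computation gives
\begin{equation}\label{prof}
g_{w_x}=ikg_w,\qquad g_{w_t}=-i\lr kg_w+e^{it\lr k}\widehat F,\qquad g_{Zw}=\lr k\partial_kg_w+e^{it\lr k}\widehat{xF}.
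\end{equation}
By linearity it suffices to treat two cases.

\emph{Case 1: $F=F_2$.} The functions $g_w$ and $\lr k^{-1}g_{Zw}$ have initial values in $L^2$ and time derivatives in $L^1_tL^2$, all bounded by the right-hand side. By \eqref{prof} this bounds $[w]$. By \eqref{id} and \eqref{prof},
\begin{equation}\label{id2}
t\Lambda S(t)g_w=xS(t)g_w-iS(t)\big(\lr k^{-1}g_{Zw}\big)+i\lr D^{-1}(xF).
\end{equation}
Multiply by $\lr x^{-2}$. The last term then has norm $O(\|F\|)$. To the other two, apply \eqref{smooth} and Minkowski's inequality. This bounds $\|\lr t^{3/4}\ell_2[w]\|_{L^2_t}$.

If $n=2$, the same argument applied to $\Gamma w$ bounds $[\Gamma w]$. Then \eqref{id2} and \eqref{loc} give $\lr t^{3/2}\ell_2[w]\lesssim[w]+[Zw]+\lr t^{1/2}\|F\|$.

\emph{Case 2: $F=F_1$, with zero data.} Now $g_w=\int_0^te^{is\lr k}\widehat F\,ds$, and \eqref{loc} gives
\[
\ell_2[w](t)\lesssim\int_0^t\lr{t-s}^{-3/2}\|\lr x^2F(s)\|\,ds .
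\]
This implies the pointwise bound for $n=2$. The $L^2_t$ bound follows from $\lr t^{3/4}\lesssim\lr s^{3/4}+\lr{t-s}^{3/4}$ and Young's inequality. Next,
\[
\|\lr kg_w(t)\|_{H^j}\lesssim\|\lr s^j\lr x^2F\|_{L^2(0,t;H^1)},\qquad j=1,2 .
\]
Indeed, the term containing $s^j$ carries a factor $k/\lr k$, so the dual of the second bound in \eqref{smooth} applies. The other terms contain at most $s^{j-1}$, and Cauchy-Schwarz in $s$ suffices. The case $j=1$ bounds $[w]$. For $j=2$ the right-hand side is $O(\log^{1/2}(2+t)\|F\|_{W_2})$. With \eqref{prof}, this bounds $\lr t^{-\nu}[\Gamma w]$.
\end{proof}

\section{Set-up and bootstrap}

\subsection{Changes of frame}

\begin{lemma}\label{frames}
Fix $|\beta_0|<\bar\beta<1$ and let $\mathcal D=\{|t|\le2+\bar\beta|x|\}$. Suppose that $\|\vec u(0)-\vec Q_{\beta_0}\|_\HH\le\delta\ll1$. Then $u$ exists in $\mathcal D$. On each line $t=s+\beta x$ with $|s|\le2$ and $|\beta|\le\bar\beta$, the function $r=u-Q(\gamma_0(x-\beta_0t))$ satisfies $\sum_{|\alpha|\le1}\|\partial_{t,x}^\alpha r\|\lesssim\delta$.

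If moreover $\eps=\|\vec r(0)\|_{\Sigma_n}<\infty$, then on these lines
\[
\sum_{|\alpha|\le3}\|\partial_{t,x}^\alpha r\|+\sum_{|\alpha|\le n}\|\lr x^n\partial_{t,x}^\alpha r\|+\|\lr xr\|_{L^\infty}\le C(\eps)\eps,
\]
with $C$ nondecreasing, and these traces are continuous in $(s,\beta)$.

If $u$ is also $\delta$-trapped with velocity $\beta_0$, then it is $C(\delta+|\beta-\beta_0|)$-trapped with velocity $0$ in any frame with velocity $|\beta|\le\bar\beta$ and origin in the unit disc.
\end{lemma}

\begin{proof}
In $\mathcal D$ the soliton and its derivatives are $O(e^{-c(|t|+|x|)})$. While $r$ is small, we therefore have $(\Box+1)r=f(r)+O(e^{-c|t|}|r|)$. The density $e=\frac12(r_t^2+r_x^2+r^2)-\int_0^rf$ is then coercive and dominates $|r_tr_x|$. Its flux through a line of slope at most $\bar\beta$ is at least $(1-\bar\beta)e$. The time slices of $\mathcal D$ are lines or pairs of half-lines, so Sobolev's inequality holds uniformly on them. The energy identity, Gronwall's lemma and continuation prove the first claim.

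The weight $(3+|x|-|t|)^{2n}$ is comparable to $\lr x^{2n}$ in $\mathcal D$, and its derivative enters the energy identity with a good sign. So the weighted energy is $O(\eps^2)$, and $|r|\lesssim\eps\lr x^{-1}\lesssim\eps\lr t^{-1}$. Since $p>3$, the suprema of $|f'(u)|$ and $|f''(u)|$ over the slices are integrable in $t$. Differentiate the equation once, then twice, and apply the linear energy estimate and Gronwall's lemma each time. For $n=2$, keep the weight in the first of these steps. This proves the higher bounds.

Continuity of the traces is clear for the linear equation with smooth, compactly supported data and source. It follows in general by approximation, using the same linear estimates.

For the last claim, local stability lets us choose the center $y(t)$ continuous, with $|y(t)-\beta_0t|\lesssim\delta(1+t)$. Each line $t'=\text{const}\ge0$ is then either one of the lines above, or passes through some point $(t,y(t))$ with $t\ge0$. In the second case apply the first claim with that point as origin.
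\end{proof}

Regularity in $\Sigma_n$ persists for finite times, so the continuity statement also applies around every point $(t,y(t))$.

\subsection{The discrete modes}
We return to the setting of Section \ref{strategy}. Differentiating $\lr{v,q'}=0$ twice gives
\begin{equation}\label{mod}
\big(\|Q'\|^2-\lr{v,q''}\big)\ddot\theta=-\lr{\mathcal N(q,v)+f(v),q'}+2\dot\theta\lr{v_t,q''}-\dot\theta^2\lr{v,q'''}.
\end{equation}
Thus $|\ddot\theta|\lesssim m^2+|\dot\theta|m$. The functions $b_\pm=\lr{v_t\pm\Omega v,\rho(\cdot-\theta)}$ satisfy $\dot b_\pm=\pm\Omega b_\pm+O(M^2)$. Since $b_+$ is bounded,
\begin{equation}\label{b}
|b_+(t)|\lesssim\int_t^\infty e^{-\Omega(s-t)}M^2ds,\qquad
|b_-(t)|\lesssim e^{-\Omega t}|b_-(0)|+\int_0^te^{-\Omega(t-s)}M^2ds .
\end{equation}
The first bound involves times beyond $T$. The next lemma, a localized form of the cone argument of \cite{BJ}, removes them.

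\begin{lemma}\label{modes}
If $\eta$ and $\delta$ are small, then $|b_+(t)|\lesssim M(t)^2$ for all $t\ge0$.
\end{lemma}

\begin{proof}
Constants in this proof do not depend on $\eta$. Let $L_\theta=-\partial_x^2+1-f'(q)$ and
\[
E=\|\omega v_t\|^2+\lr{L_\theta(\omega v),\omega v}+\dot\theta^2+C_1(b_+^2+b_-^2).
\]
We have $\lr{\omega v,q'}=O(\eta m)$ and $\lr{\omega v,\rho(\cdot-\theta)}=(b_+-b_-)/(2\Omega)+O(\eta m)$. Since $L$ is coercive on $\{\rho,Q'\}^\perp$, we get $E\approx M^2$ for $C_1$ large and $\eta$ small.

In $\dot E$, the main terms from the first two summands cancel up to the commutator $[L_\theta,\omega]v$, whose norm is $O(\eta m)$. The nonlinear and modulation terms contribute $O(\delta M^2)$. Hence
\[
\dot E\le C(\eta+\delta)E+Cb_+^2\le\tfrac\Omega4E+Cb_+^2 .
\]
Fix $t$ and let $\mu=\sup_{s\ge t}e^{-\Omega(s-t)/4}M(s)<\infty$. By \eqref{b}, $|b_+(s)|\lesssim\delta\mu e^{\Omega(s-t)/4}$ for $s\ge t$. Gronwall's lemma gives $E(s)\lesssim(E(t)+\delta^2\mu^2)e^{\Omega(s-t)/2}$. So $\mu\lesssim M(t)+\delta\mu$, that is, $\mu\lesssim M(t)$. Using \eqref{b} again, $|b_+(t)|\lesssim\mu^2\lesssim M(t)^2$.
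\end{proof}

For the rest of this section we assume the hypotheses of Proposition \ref{apriori}, and set $\eps_1=\|\vec v(0)\|_{\Sigma_n}+X^2$. We have $\int_0^Tm\lesssim X$ and $\int_t^Tm^2\lesssim X^2\lr t^{-1-n/2}$. Integrating \eqref{mod} backward from $T$ gives
\begin{equation}\label{theta}
|\theta|+\lr t|\dot\theta|\lesssim X^2\lr t^{-n/2}.
\end{equation}
Thus $\omega\approx\omega_0$, and $M$ obeys the same bounds as $m$. For $\lambda:=M^2+|\theta|m$ we obtain
\begin{equation}\label{lambda}
\lambda\lesssim X^2\lr t^{-n-1/2},\qquad\|\lr t^{5/4}\lambda\|_{L^2_t}\lesssim X^2 .
\end{equation}
Let $d(t)=\|(1-P_c)\vec v\|_\HH$. Since $\lr{v,q'}=0$ and $\lr{v_t,q'}=\dot\theta\lr{v,q''}$, we have $d\lesssim|b_+|+|b_-|+\lambda$. By \eqref{b} and Lemma \ref{modes},
\begin{equation}\label{disc}
|b_+|+|b_-|\lesssim\eps_1\lr t^{-n-1},\qquad d\lesssim\eps_1\lr t^{-n-1/2}.
\end{equation}

By \eqref{veq}, the function $w=w_+$ solves
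\begin{equation}\label{weq}
(\Box+1)w=F_1+F_2,\qquad F_1=UG+Kf(v),\qquad F_2=U_0f(v).
\end{equation}
The estimates below apply equally to $w_-$, by reflection.

\subsection{Quadratic term analysis}

\begin{lemma}\label{quad}
$\|F_1\|_{W_n}+\|G+f(v)\|_{L^1_tH^2}\lesssim X^2$.
\end{lemma}

\begin{proof}
For bounded $q>0$ and $v$, Taylor's formula gives
\[
|\partial_q^i\partial_v^j\mathcal N(q,v)|\lesssim q^{1-i}|v|^{2-j},\qquad i+j\le2 .
\]
Only the case $i=2$ needs more than a bound on $f'''$. There we use $|f^{(4)}|\lesssim q^{p-4}$ near $q$ if $|v|\le q/2$, and $|\partial_q^2\mathcal N|\lesssim|v|\le2v^2/q$ otherwise.

Since $|q'|+|q''|\lesssim q\lesssim e^{-|x|}$, it follows that
\[
\|\lr x^2G\|_{H^1}+\|\sech(x/2)f(v)\|_{H^1}\lesssim\lambda .
\]
Lemma \ref{Ulem}(i) and \eqref{lambda} now bound $\|F_1\|_{W_n}$.

Using also $\|\omega v\|_{H^2}\lesssim(Xm)^{1/2}$, we get
\[
\|G\|_{H^2}\lesssim\lambda+(|\theta|+m)\|\omega v\|_{H^2}\lesssim\lambda+X^{3/2}\lr t^{-7/8}\big(\lr t^{3/4}m\big)^{1/2}.
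\]
This has integral $O(X^2)$ because $\lr t^{-7/8}\in L^{4/3}$. Finally, $\|f(v)\|_{H^2}\lesssim\|v\|_{L^\infty}^{p-1}\|v\|_{H^2}\lesssim X^p\lr t^{-(p-1)/2}$ is integrable.
\end{proof}

\subsection{Power term analysis}

\begin{lemma}\label{power}
We have
\[
\lr t\sum_{|\alpha|\le n}\|\Gamma^\alpha F_2\|+\sum_{|\alpha|<n}\|\lr x\Gamma^\alpha F_2\|\lesssim X^p\lr t^{-2\nu}.
\]
Consequently $\|F_2\|_{Y_n}\lesssim X^p+X^{p-1}\|\vec v(0)\|_{\Sigma_n}$.
\end{lemma}

\begin{proof}
For a multiplier $\mathsf m$ we have $[Z,\mathsf m(D)]=i\mathsf m'(D)\partial_t$, and reflection preserves each $\Gamma$ up to sign. So it suffices to prove the bounds for $f(v)$ and $\sigma f(v)$.

By symmetry we estimate $f(v)$ on $x\ge0$ only. There $v=w+r$ with $r=K_1Uv+(1-P_c)v$. The equation gives $\|\partial_{t,x}^\alpha v\|\lesssim X$ for $|\alpha|\le2$, so Lemma \ref{Ulem}(ii) yields
\[
|\Gamma^\alpha r|\lesssim X\lr t^{|\alpha|}e^{-x/2},\qquad|\alpha|\le2 .
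\]
By the chain rule, $|\Gamma^\alpha f(v)|\lesssim|v|^{p-1}|\Gamma^\alpha v|$ for $|\alpha|\le1$. For $|\alpha|=2$ there are additional terms bounded by
\[
|v|^{p-2}|\Gamma v|^2\le|v|^{p-2}\big(|\Gamma w|^2+2|\Gamma v||\Gamma r|\big).
\]
Apply \eqref{wb} to $w$ and, if $n=2$, to $\Gamma w$. The terms without $r$ are then bounded in $L^2$ by
\[
\|v\|_{L^\infty}^{p-1}\|\Gamma^\alpha w\|+\mathbf 1_{n=2}\|v\|_{L^\infty}^{p-2}\sum_\Gamma\|\Gamma w\|_{L^4}^2\lesssim X^p\lr t^{2\nu-\frac{p-1}2}=X^p\lr t^{-1-2\nu}.
\]
For the terms with $r$, use $\|e^{-|x|/2}v^2\|\lesssim m^2$ and $\|e^{-|x|/2}v\,\Gamma v\|\lesssim\lr tm^2$. They are bounded by
\[
X\lr t^nm^2\|v\|_{L^\infty}^{p-3}\lesssim X^p\lr t^{-(p-1)/2}.
\]
The terms where a field falls on $\sigma$ are supported in $[-1,1]$. They are $O(\lr t^nm^2\|v\|_{L^\infty}^{p-2})$ in $L^2$, which is smaller still.

For $|\alpha|<n$, the weight $\lr x$ costs a factor $\lr t$ in the terms without $r$, by \eqref{wb}. It costs nothing in the localized terms.
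\end{proof}

\subsection{Proof of Proposition \ref{apriori}}
Lemmas \ref{inhom}, \ref{quad} and \ref{power}, together with the flat energy estimate, give
\[
\|w_\pm\|_{(n)}+\sup_t\|\vec w_\pm\|_{H^3\times H^2}\lesssim\eps_1 .
\]
By \eqref{disp}, $\|w_\pm\|_{L^\infty}\lesssim\eps_1\lr t^{-1/2}$. Lemma \ref{Ulem}(ii) and \eqref{disc} transfer the Sobolev and $L^\infty$ bounds to $v$. Lemma \ref{Ulem}(iii), applied to $v$ and $v_t$, gives
\begin{equation}\label{poinc}
m+\|\lr x^{-A-1}v\|_{L^\infty}\lesssim\sum_\pm\ell_A[w_\pm]+d,\qquad A=1,2 .
\end{equation}
Take $A=2$ for the $L^2_t$ bound. Take $A=n$ for the pointwise bounds, using \eqref{wb} when $n=1$. The remaining claims follow from \eqref{theta} and \eqref{disc}. \qed

\section{Sharp asymptotics}

\begin{proof}[Proof of Theorem \ref{thm2}]
Stationary phase, density and \eqref{loc} show that $t^{1/2}e^{it}S(t)g\to(2\pi i)^{-1/2}g(0)$ in $\lr xL^2$ for every $g\in H^1$. By \eqref{id}, $t^{3/2}e^{it}\Lambda S(t)g$ converges in $\lr x^2L^2$ for every $g\in H^2$.

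We claim that $t^{3/2}e^{it}\Lambda S(t)g_{w_\pm}(t)$ also converges there. Split $w_\pm$ into a free wave and the Duhamel integrals of $F_1$ and $F_2$.
\begin{itemize}
\item[-] The free wave has just been treated.
\item[-] We have $\|\lr x^2F_1(s)\|\lesssim\eps^2\lr s^{-5/2}$. So the times $s\ge t/2$ contribute $o(1)$, and dominated convergence applies to $s\le t/2$.
\item[-] For $F_2$, Lemma \ref{power} and \eqref{prof} show that $g_w$ and $g_{Zw}$ converge in $H^1_k$. Now use \eqref{id2}.
\end{itemize}
By Lemma \ref{inhom}, the last two limits are $O(\eps^2)$.

The proof of Lemma \ref{Ulem}(iii) expresses $\omega_0P_cv\in H^1$ as a bounded real-linear function of the pair $\Lambda S(t)g_{w_\pm}\in\lr x^2L^2$. With \eqref{disc}, this gives a function $\Phi$ such that
\[
\big\|\omega_0\big(t^{3/2}v-\operatorname{Re}(e^{-it}\Phi)\big)\big\|_{H^1}\to0 .
\]
Translate \eqref{veq} in time by $2\pi j$, multiply by $(2\pi j)^{3/2}$ and let $j\to\infty$. This shows that $L\Phi=\Phi$, that is, $\Phi''=V\Phi$.

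Since $V'=-f''(Q)Q'$, equation \eqref{mod} gives
\[
\|Q'\|^2\ddot\theta=\frac12\int V'v^2\,dx+o(t^{-3})=\frac1{4t^3}\int V'\big(|\Phi|^2+\operatorname{Re}(e^{-2it}\Phi^2)\big)dx+o(t^{-3}).
\]
Integrate twice from infinity. The oscillating term contributes $O(t^{-2})$, and
\[
\int V'|\Phi|^2=-2\operatorname{Re}\int\Phi''\,\overline{\Phi'}=|\Phi'(-\infty)|^2-|\Phi'(+\infty)|^2 .
\]
This proves the formula for $\lim t\theta$.

It remains to give examples. Let $J_\pm=J(\pm\,\cdot,0)$. These functions are linearly independent by genericity, and both are orthogonal to $\rho$ and $Q'$. Insert $\psi(x,k)=\mathsf T'(0)kJ_-(x)+O(k^2)$ in \eqref{inv} and apply stationary phase to the free part. This gives
\[
\Phi=c_*\sum_\pm\lr{v(0)+iv_t(0),J_\pm}J_\pm+O(\eps^2),\qquad c_*\ne0 .
\]
Choose a real Schwartz function $\varphi$ with $\lr{\varphi,J_+}=1$ and $\lr{\varphi,J_-}=0$. For small $s$, \cite{NS} provides a trapped solution with data $\vec Q_0+s(\varphi,0)+h(\rho,\Omega\rho)$, where $h=O(s)$.

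The final frame is $O(s)$-close to the original one. By Lemma \ref{frames}, $\vec v(0)$ therefore equals $s(\varphi,0)$ up to multiples of $\rho$ and $Q'$ in each component, and up to an error that is $O(s^2)$ in $L^2$ and $O(s)$ in $\lr x^{-2}L^2$. By interpolation this error is $o(s)$ in $L^1(\lr x\,dx)$. Hence $\Phi=sc_*J_++o(s)$. Since $J_+'(+\infty)=0\ne J_+'(-\infty)$, the proof is complete.
\end{proof}

\section{Quartic term analysis in the energy space}

\subsection{A quintilinear estimate}
We use functions of bounded $2$-variation, following \cite{KT,HHK}. For a right-continuous $h:[0,T)\to L^2$, extended by zero, let
\[
\|h\|_{V^2}^2=\sup_t\|h(t)\|^2+\sup_{0\le t_0<t_1<\dots<T}\sum_i\|h(t_{i+1})-h(t_i)\|^2 .
\]
A \emph{half wave} is a function $u=e^{\pm it\lr D}h(t)$. We set $\|u\|_{V^2H^s}=\|\lr D^sh\|_{V^2}$.

\begin{proposition}\label{five}
For half waves with arbitrary signs, uniformly in $T$, we have $\|u\|_{L^4_tL^\infty_x}\lesssim\|u\|_{V^2H^1}$ and
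\[
\Big|\iint\sigma\,u_0u_1u_2u_3u_4\,dx\,dt\Big|\lesssim\|u_0\|_{V^2L^2}\prod_{j=1}^4\|u_j\|_{V^2H^1}.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: linear and bilinear bounds.} A free half wave can be written as
\[
u=\int e^{\pm i(t\cosh\xi+x\sinh\xi)}\phi(\xi)\,d\xi,\qquad\|\phi\|\approx\|u(0)\|_{H^{1/2}}.
\]
Fix a small absolute constant $\kappa>0$. For $l\in\mathbb Z$, let $u^l$ be the frequency projection of a half wave $u$ to $\xi\in[\kappa l,\kappa(l+1))$. There $\lr k\approx N_l:=\cosh\kappa l$.

Let $u,\tilde u$ be free half waves of norm $1$ in $H^{1/2}$. Strichartz's $L^6$ estimate \cite{St}, Cauchy-Schwarz in $\xi$, and the $TT^*$ argument based on \eqref{dyadic} give
\begin{equation}\label{str}
\|u^l\|_{L^a_{t,x}}\lesssim1\quad(6\le a\le\infty),\qquad\|u^l\|_{L^4_tL^\infty_x}\lesssim N_l^{1/4}.
\end{equation}
The maps $(\xi,\xi')\mapsto(\cosh\xi,\sinh\xi)\pm(\cosh\xi',\sinh\xi')$ are injective on $\{\xi>\xi'\}$, with Jacobian $|\sinh(\xi-\xi')|$. By Plancherel's theorem,
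\[
\|u^l\tilde u^{l'}\|_{L^2_{t,x}}\lesssim e^{-\kappa|l-l'|/2},\qquad|l-l'|\ge2 .
\]

Now let $u,\tilde u$ have norm $1$ in $V^2H^{1/2}$. Approximate the profile $h$ by the step function that is updated whenever $h$ has moved by $2^{-i}$. Taking differences, we get $u=\sum_{i\ge0}u_{(i)}$, where $u_{(i)}$ consists of $O(4^i)$ free waves of size $O(2^{-i})$ on disjoint time intervals. Summing over these intervals gives \eqref{str} for $u_{(i)}$, with the extra factors $2^{-i(1-2/a)}$ and $2^{-i/2}$ respectively. So \eqref{str} holds for $u$. In the same way,
\[
\|u^l_{(i)}\tilde u^{l'}_{(i')}\|_{L^2_{t,x}}\lesssim e^{-\kappa|l-l'|/2},\qquad\|u^l_{(i)}\tilde u^{l'}_{(i')}\|_{L^3_{t,x}}\lesssim2^{-2(i+i')/3}.
\]
Interpolating and summing in $i,i'$, we obtain
\begin{equation}\label{bil}
\|u^l\tilde u^{l'}\|_{L^{12/5}_{t,x}}\lesssim e^{-\kappa|l-l'|/4},\qquad|l-l'|\ge2 .
\end{equation}
Also, \eqref{str} gives $\|u^l\|_{L^4_tL^\infty_x}\lesssim N_l^{-1/4}\|u\|_{V^2H^1}$. This is summable in $l$ and proves the first claim.

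\emph{Step 2: decomposition.} Normalize the five norms to $1$. For $0<\mu\le1$, let $\sigma_\mu$ be a smooth frequency truncation of $\sigma$ to $|k|\le\mu$. Since $|\widehat\sigma(k)|\lesssim|k|^{-1}$ for $k\neq0$,
\[
\|\sigma_\mu\|_{L^\infty}\lesssim1,\qquad\|\sigma-\sigma_\mu\|\lesssim\mu^{-1/2}.
\]
Placing $u_0$ in $L^\infty_tL^2_x$ and the other factors in $L^4_tL^\infty_x$, we may replace $\sigma$ by $\sigma_1$.

Decompose each $u_j$ into the pieces $u_j^{l_j}$. Their $V^2H^{1/2}$ norms are $O(A_j)$, where $A_0=N_{l_0}^{1/2}$ and $A_j=N_{l_j}^{-1/2}$ for $j\ge1$. A term vanishes unless its two largest frequencies are comparable. For the remaining terms, $\prod_jA_j\lesssim(\min_jN_{l_j})^{-3/2}$. Order the five indices as $l_{(1)}\le\dots\le l_{(5)}$.

\emph{Step 3: two transversal pairs.} Suppose that $l_{(4)}-l_{(1)}\ge2$ and $l_{(5)}-l_{(2)}\ge2$. Apply \eqref{bil} to these two pairs and the $L^6$ bound to the remaining factor. Since $\frac5{12}+\frac5{12}+\frac16=1$, the term is
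\[
O\Big(e^{-\kappa(l_{(5)}-l_{(1)})/4}\big(\min_jN_{l_j}\big)^{-3/2}\Big),
\]
which is summable over $\mathbb Z^5$.

\emph{Step 4: four nearly parallel waves.} Otherwise four of the indices lie in some set $\{l,l+1\}$. Put $N=N_l$ and $\mu=\kappa/N$. The fifth frequency is $O(N)$, which leaves $O(\log2N)$ choices for its index. At least three of $u_1,\dots,u_4$ have frequency $\approx N$, so $\prod_jA_j\lesssim N^{-1}$. As in Step 2, replacing $\sigma_1$ by $\sigma_\mu$ costs $O(N^{1/2}N^{-3/4})$.

Next, smoothly truncate the five profiles to time frequencies at most $\mu$, one at a time. A truncated profile is an average of time translates, so it still obeys \eqref{str}. From $\int\|h(t+s)-h(t)\|^2dt\lesssim|s|\|h\|_{V^2}^2$, the part removed from $u_j^{l_j}$ is $O(\mu^{-1/2}A_j)$ in $L^2_{t,x}$. With the other four factors in $L^8_{t,x}$, each truncation costs $O(N^{1/2}N^{-1})$. All these errors are summable, since $\sum_lN_l^{-1/4}\log2N_l<\infty$.

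The integral that remains is zero. If it were not, the space-time Fourier supports would give
\[
\sum_{j=0}^4\pm(\cosh\xi_j,\sinh\xi_j)=O(\mu),
\]
with four of the $\xi_j$ within $2\kappa$ of $\kappa l$. Apply the Lorentz boost $\xi\mapsto\xi-\kappa l$, whose matrix has norm at most $2N$. Four of the vectors become $\pm(1,0)+O(\kappa)$. So the fifth becomes $(e,0)+O(\kappa)$ with $e\in\{0,\pm2,\pm4\}$, and with absolute implied constants. Its Minkowski square is $1$, which is impossible for small $\kappa$.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Since $u$ is even, $\theta\equiv0$, $v=u-Q$ and $w_+=w_-=:w$. Let $\eps=\|\vec v(0)\|_\HH\lesssim\delta$ and
\[
Y(T)=\|g_w\|_{V^2([0,T))}+\|m\|_{L^2(0,T)}.
\]
This function is continuous and $Y(0+)\lesssim\eps$. The function $w$ is a sum of two half waves of size $O(Y)$ in $V^2H^1$.

In \eqref{weq} we now have $G=6Q^2v^2+4Qv^3$, so $\|F_1\|\lesssim m^2$. By evenness,
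\[
F_2=\sigma v^4+(\mathsf R+\mathsf T)(D)(\sigma v^4)_- .
\]
Reflection and the multiplier are bounded on $L^2$ and commute with $\lr D$. For $x\ge0$, Lemma \ref{Ulem}(ii) gives $|v-w|\lesssim e^{-x}(\|w\|_{L^\infty}+m)$. The same bound is trivial on $[-1,0]$. Hence $\|\sigma(v^4-w^4)\|_{L^1_tL^2}\lesssim Y^4+Y^2$, and Proposition \ref{five} yields
\begin{equation}\label{dual}
\Big|\int_0^T\big\langle F_1+F_2,\,e^{-it\lr D}h(t)\big\rangle\,dt\Big|\lesssim(Y^2+Y^4)\|h\|_{V^2}.
\end{equation}

We use \eqref{dual} twice. First take step functions $h=\sum\mathbf 1_{I_i}h_i$ with $\sum\|h_i\|^2=1$. These have $\|h\|_{V^2}\lesssim1$, so $\|g_w\|_{V^2}\lesssim\eps+Y^2+Y^4$. Next take
\[
h(t)=\int_t^Te^{is\lr D}\Lambda\lr x^{-2}H(s)\,ds,\qquad\|H\|_{L^2_{s,x}}=1 .
\]
The dual of \eqref{smooth}, applied on each interval of a partition, gives $\|h\|_{V^2}\lesssim1$. By duality, and \eqref{smooth} for the free part, $\|\ell_2[w]\|_{L^2_t}\lesssim\eps+Y^2+Y^4$.

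By \eqref{b}, $\|b_\pm\|_{L^2(0,T)}\lesssim\eps+\delta Y$, where for $b_+$ we use Lemma \ref{modes}. Here $d\approx|b_+|+|b_-|$, and \eqref{poinc} holds because it depends only on Lemma \ref{Ulem}. Altogether,
\[
Y\lesssim\eps+\delta Y+Y^2+Y^4,
\]
so $Y(T)\lesssim\eps$ for all $T$.

A function of bounded $2$-variation has a limit at infinity. Thus $\vec w-\vec w_\infty\to0$ in $\HH$ for some free wave $w_\infty$, and in particular $\vec w\rightharpoonup0$. By Lemma \ref{Ulem}(ii) and dominated convergence, $K_1\vec w\to0$ in the energy norm on $x>0$. Also $b_\pm\to0$, by \eqref{b} and $m\in L^2(0,\infty)$. Hence $\vec v-\vec w_\infty\to0$ in the energy norm on $x>0$.

Split $w_\infty=w_R+w_L$ by restricting its profile to $k>0$ and to $k<0$. By non-stationary phase and density, the energies of $w_R$ on $x<0$ and of $w_L$ on $x>0$ tend to zero. Since $v$ is even, the theorem holds with $v_\infty(t,x)=w_R(t,x)+w_R(t,-x)$. \qed

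\begin{thebibliography}{99}
\bibitem{BJ} P. Bates, C. Jones, \emph{Invariant manifolds for semilinear partial differential equations}, Dynamics Reported 2 (1989).
\bibitem{BCS} P. Bizo\'n, T. Chmaj, N. Szpak, \emph{Dynamics near the threshold for blowup in the one-dimensional focusing nonlinear Klein-Gordon equation}, arXiv:1012.1033.
\bibitem{BP} V. Buslaev, G. Perelman, \emph{Scattering for the nonlinear Schr\"odinger equation: states close to a soliton}, St. Petersburg Math. J. 4 (1993).
\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007).
\bibitem{CDKP} G. Chen, G. Y. Diebou, A. Kairzhan, F. Pusateri, \emph{Global dynamics for the 1D quartic Klein-Gordon equation with an internal mode}, arXiv:2610.06456.
\bibitem{CLY} G. Chen, Y. Li, Z. Yang, \emph{Asymptotic stability of moving kinks with an internal mode}, arXiv:2611.13279.
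\bibitem{CL} G. Chen, J. L\"uhrmann, \emph{Asymptotic stability of the sine-Gordon kink}, arXiv:2411.07004.
\bibitem{CG} C. Collot, P. Germain, \emph{Asymptotic stability of solitary waves for one dimensional nonlinear Schr\"odinger equations}, preprint (2023).
\bibitem{CGV} S. Cuccagna, V. Georgiev, N. Visciglia, \emph{Decay and scattering of small solutions of pure power NLS in $\R$ with $p>3$ and with a potential}, Comm. Pure Appl. Math. 67 (2014).
\bibitem{DT} P. Deift, E. Trubowitz, \emph{Inverse scattering on the line}, Comm. Pure Appl. Math. 32 (1979).
\bibitem{DK} R. Donninger, J. Krieger, \emph{A vector field method on the distorted Fourier side and decay for wave equations with potentials}, arXiv:1307.2392.
\bibitem{HHK} M. Hadac, S. Herr, H. Koch, \emph{Well-posedness and scattering for the KP-II equation in a critical space}, Ann. Inst. H. Poincar\'e C 26 (2009).
\bibitem{KP} A. Kairzhan, F. Pusateri, \emph{Asymptotic stability near the soliton for quartic Klein-Gordon in 1D}, arXiv:2206.15008.
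\bibitem{Kl} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein-Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985).
\bibitem{KM} H. Koch, J. Marzuola, \emph{Small data scattering and soliton stability in $\dot H^{-1/6}$ for the quartic KdV equation}, Anal. PDE 5 (2012).
\bibitem{KT} H. Koch, D. Tataru, \emph{Dispersive estimates for principally normal pseudodifferential operators}, Comm. Pure Appl. Math. 58 (2005).
\bibitem{KK} E. Kopylova, A. Komech, \emph{On asymptotic stability of moving kink for relativistic Ginzburg-Landau equation}, Comm. Math. Phys. 302 (2011).
\bibitem{KMM} M. Kowalczyk, Y. Martel, C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022).
\bibitem{KMMV} M. Kowalczyk, Y. Martel, C. Mu\~noz, H. Van Den Bosch, \emph{A sufficient condition for asymptotic stability of kinks in general $(1+1)$-scalar field models}, Ann. PDE 7 (2021).
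\bibitem{KNS} J. Krieger, K. Nakanishi, W. Schlag, \emph{Global dynamics above the ground state energy for the one-dimensional NLKG equation}, Math. Z. 272 (2012).
\bibitem{LLS} H. Lindblad, J. L\"uhrmann, A. Soffer, \emph{Decay and asymptotics for the one-dimensional Klein-Gordon equation with variable coefficient cubic nonlinearities}, SIAM J. Math. Anal. 52 (2020).
\bibitem{LS} J. L\"uhrmann, W. Schlag, \emph{On codimension one stability of the soliton for the 1D focusing cubic Klein-Gordon equation}, arXiv:2302.05273.
\bibitem{NS} K. Nakanishi, W. Schlag, \emph{Invariant manifolds around soliton manifolds for the nonlinear Klein-Gordon equation}, arXiv:1102.5583.
\bibitem{Sch} T. Schottdorf, \emph{Global existence without decay for quadratic Klein-Gordon equations}, arXiv:1209.1518.
\bibitem{St} R. Strichartz, \emph{Restrictions of Fourier transforms to quadratic surfaces and decay of solutions of wave equations}, Duke Math. J. 44 (1977).
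\bibitem{Tao} T. Tao, \emph{Scattering for the quartic generalised Korteweg-de Vries equation}, J. Differential Equations 232 (2007).
\end{thebibliography}

\end{document}
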